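\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\rp}{{\mathbb R}{\mathbb P}}
\newcommand{\cp}{{\mathbb C}{\mathbb P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Nash conjecture for non-orientable 4-manifolds]{The nonprojective Nash conjecture\\ for non-orientable 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, connected, non-orientable, smooth 4-manifold is diffeomorphic to the real part of a smooth Moishezon fourfold that is birational to $\p^4$ over $\R$. The proof approximates configurations of surfaces by rational surfaces and then contracts ruled divisors whose normal bundle is the right one only along the real points.
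\end{abstract}

\maketitle

\section{Introduction}

Nash conjectured that every closed, connected manifold is the real part of a smooth, projective, rational variety \cite{nash}. This fails for surfaces \cite{com}, for threefolds \cite{k98} and, by a theorem of Viterbo, for every hyperbolic manifold of dimension $\geq 3$ \cite{kha}. Koll\'ar discovered that in dimension 3 the conjecture becomes true once projective varieties are replaced by Moishezon manifolds \cite{k02}. This article is about the next dimension.

\begin{ques}\label{ques}
Which closed, connected, smooth 4-manifolds are real parts of rational Moishezon fourfolds?
\end{ques}

\begin{defn}[Real Moishezon manifolds]\label{defs}
A {\it real Moishezon manifold} is a smooth, proper, geometrically irreducible algebraic space $X$ over $\R$. Thus $X(\C)$ is a compact complex manifold with an antiholomorphic involution whose fixed locus is $X(\R)$. It is {\it rational} if it is birational to $\p^n$ over $\R$.

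A closed subset is {\it imaginary} if it has no real points. We write $X\approx X'$ if $X$ and $X'$ become isomorphic after removing imaginary closed subsets. A smooth, separated, irreducible space of finite type with compact real part has a smooth compactification with imaginary boundary, by \cite{clo} and resolution.

A divisor in a fourfold $X$ is {\it exceptional} if it is disjoint from an open subset $U\subset X$ that is isomorphic to the complement of a closed subset of codimension $\geq2$ in $\p^4$.
\end{defn}

In the differentiable category, any two closed, connected manifolds of the same dimension are related by blow-ups and blow-downs \cite{bm,mik}. The problem is to make the blow-downs algebraic. For threefolds, \cite{k02} achieves this by approximating knots by rational curves, using \cite{bk}, and flopping these curves. Approximation of loops is by now known on all rationally connected varieties \cite{bw,wu}.

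In dimension 4 one has to approximate surfaces, and two new difficulties appear. First, the Zariski closure of an approximating surface usually has isolated real points. Koll\'ar and Mangolte studied such points for curves on rational surfaces and found that they cannot always be removed \cite{km}; see \cite{ban} for submanifolds of $\R^n$. Second, the divisors that should be contracted have normal bundles that are far too negative. We overcome both difficulties and obtain the following.

\begin{thm}\label{main}
Every closed, connected, non-orientable, smooth 4-manifold is diffeomorphic to $X(\R)$ for some rational, real Moishezon fourfold $X$.
\end{thm}

\begin{cor}\label{cor}
For every closed, connected, smooth 4-manifold $M$, the blow-up $M\#\rp^4$ of one point is the real part of a rational Moishezon fourfold. \qed
\end{cor}

There is no restriction on the fundamental group or on the smooth structure. For instance, Theorem \ref{main} applies to the fake projective spaces of \cite{cs}. It also applies to non-orientable hyperbolic manifolds, for which $X$ cannot be projective. We do not settle Question \ref{ques} for orientable manifolds; see (\ref{orient}).

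\begin{notation}
The Hirzebruch surface $\F_1\to\p^1$ is the blow-up of $\p^2$ at a real point; its real part is a Klein bottle. We write $\p(N)$ for the bundle of lines in $N$, and we use additive notation for line bundles. Strict transforms and pull-backs usually keep their names.

If a blow-up creates singularities along an imaginary set, we resolve them without further mention, leaving the smooth locus unchanged. A construction performed on a complex subvariety that is disjoint from its conjugate is always performed on the conjugate as well.
\end{notation}

Our main algebraic tool is a contraction theorem in which the usual condition that the normal bundle have degree $-1$ is replaced by a parity condition.

\begin{thm}\label{contr}
Let $\rho\colon P\to Z$ be either $Z\times\p^1\to Z$, where $Z$ is a smooth, projective, rational real surface, or $\p^1\times\F_1\to\p^1\times\p^1$. Let $X$ be a real Moishezon fourfold and $E+D_1+\dots+D_n$ a reduced exceptional divisor, with prime components that are smooth at their real points. Assume the following.
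\begin{enumerate}
\item $E\approx P$, and the normal bundle of $E(\R)$ is nontrivial on the real fibers of~$\rho$.
\item Near $E(\R)$, each $D_j$ is either disjoint from $E$ or meets it transversally along a section of $\rho$ that is regular over $Z(\R)$. These sections have disjoint real parts.
\end{enumerate}
Then there is a rational, real Moishezon fourfold $X'$ and a surface $Z'\subset X'$ such that $Z'\approx Z$ and $X\approx B_{Z'}X'$, the map $E\dashrightarrow Z'$ being $\rho$. The images $D'_j\subset X'$ satisfy $D'_j\approx D_j$ and their sum is exceptional.
\end{thm}

On a rational surface, the topology of the real part bounds the self-intersection of most real rational curves \cite{km}. The point of Theorem \ref{contr} is that on a fourfold the normal degree can be raised at will, at the expense of rational curves without real points.

Theorem \ref{contr} is proved in Section \ref{sec.contr}. In Section \ref{sec.top} we bring a non-orientable 4-manifold to a standard form by moves that can be undone by blow-ups followed by contractions of this kind. The centers of these blow-ups are made algebraic in Section \ref{sec.approx}. We use the following result of Kreck \cite{kre}; see also \cite[Sec.~1]{kpt}.

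\begin{thm}[Kreck]\label{kreck}
Let $M_1,M_2$ be closed, connected, non-orientable, smooth 4-manifolds with the same fundamental group $\pi$ and orientation character $w$, whose fundamental classes have the same image in $H_4(\pi,\z^w)$. Then $M_1\#a\cp^2$ and $M_2\#b\cp^2$ are diffeomorphic for some $a,b\geq0$. \qed
\end{thm}

\section{Contracting ruled divisors}\label{sec.contr}

We rely on the classical criterion of \cite{art,fn}. If a divisor $G$ in a smooth, separated algebraic space is a $\p^k$-bundle over a smooth base and $\OO(G)$ has degree $-1$ on the lines in the fibers, then $G$ can be blown down to its base, and the result is again smooth and separated. The use of imaginary centers to lower normal bundles goes back to \cite{k02}.

\begin{say}[Three basic steps]\label{steps}
Let $E$ be a smooth divisor in a Moishezon manifold $X$ of any dimension and set $N=\OO(E)|_E$. The following steps change $(E,N)$ without changing $X$ near its real points.

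\medskip
(\ref{steps}.1) {\it Twisting.} Let $A$ be an effective imaginary divisor on $E$ and blow up $A\subset X$. If $E=(t=0)$ and $A=(t=h=0)$, then the strict transform of $E$ lies in the smooth chart $t=t'h$. The new pair is $(E,N-A)$.

For another divisor $D$, the restriction $D|_E$ does not increase. If $D|_E\geq A$ then it decreases by at least $A$, since $hg_0+tg_1=h(g_0+t'g_1)$.

\medskip
(\ref{steps}.2) {\it Blowing up.} Blow up $X$ along a smooth imaginary center $W\subset E$ of codimension $\geq 2$ in $E$. The new pair is $(B_WE,N-F)$, where $F\subset B_WE$ is the preimage of $W$.

\medskip
(\ref{steps}.3) {\it Blowing down.} Assume that $E=B_WE_1$ with $W$ smooth and imaginary, and that $N=N_1+F$ with $N_1$ pulled back from $E_1$. On the fibers of $F\to W$ the normal bundle of $F\subset X$ is $\OO(-1)^2$. Blow up $F$ and contract the new divisor in the other direction. The new pair is $(E_1,N_1)$.
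\end{say}

Now fix the data of Theorem \ref{contr}. We say that a pair $(E',N')$ is {\it attained} if there is a Moishezon fourfold $X^*\approx X$ in which the strict transform of $E+\sum D_j$ is exceptional and that of $E$ is the smooth threefold $E'$, with normal bundle $N'$. Every center below either has codimension $\geq2$ or is disjoint from $U$, so exceptionality is always preserved. By embedded resolution, some pair is attained.

\begin{lem}\label{conv}
Let $q\colon Q\to E'$ be a projective birational morphism of Moishezon threefolds, where $E'\approx P$. Assume that $q$ is an isomorphism outside an imaginary subset $W\subset E'$.
\begin{enumerate}
\item If $(Q,N)$ is attained then so is $(E',N')$ for some $N'$.
\item There is a line bundle $A$ on $Q$, independent of $N$, such that if $(E',N)$ is attained then so is $(Q,q^*N-A)$.
\end{enumerate}
Apart from twists, only centers lying over $W$ are used.
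\end{lem}

\begin{proof}
By weak factorization \cite{akmw,at}, $q$ is a composite of blow-ups and blow-downs over $E'$, with smooth irreducible centers lying over $W$. Blow-ups are realized by (\ref{steps}.2). In order to blow down a divisor $F$ by (\ref{steps}.3), the normal bundle must have degree $-1$ on a general contracted line $\lambda\subset F$.

The center of $F$ on $P$ is imaginary. Dividing a sum of squares of its equations by a general positive form, we get a rational function $g$ that vanishes along $F$ and has no real zeros or poles. Write $\dv g=aF+A_1-A_2$, where the $A_i$ are effective, imaginary and do not contain $F$. Then $A_1\cdot\lambda\geq a>0$. Twisting by a multiple of $A_1$ and then by a multiple of $F$ gives degree $-1$.

These twists depend only on degrees on contracted lines, to which a line bundle pulled back from $E'$ does not contribute. This proves the uniformity in (2).
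\end{proof}

Next we find the curves that pay for the increase of the normal bundle; compare the general position lemma in \cite[Sec.~5]{k02}.

\begin{lem}\label{curve}
Let $X\supset U$ be as in Definition \ref{defs}, let $G\subset X_\C$ be a smooth divisor disjoint from $U$ and $o\in G$ a non-real point. After blow-ups over a non-real point of $U$, there is a smooth rational curve $C$ with trivial normal bundle that is disjoint from its conjugate, meets $G$ transversally at $o$, and otherwise lies over $U$.
\end{lem}

\begin{proof}
Take a formal arc through $o$, transversal to $G$, whose generic point is in $U$. Every arc in $\p^4$ that agrees with its image to high enough order lifts to $X$ with the same 1-jet. Let $f\colon\p^1_\C\to\p^4_\C$ be a general map of degree $d\gg1$ with this jet at $0$. Away from $0$, its 1-jets at any two points are arbitrary. By a dimension count, $f|_{\p^1\setminus0}$ is an embedding into $U$ whose image misses its conjugate. Let $C\subset X_\C$ be the lift.

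The identification of $f^*T_{\p^4}$ with $T_X|_C$ has a pole only at $0$, of order bounded independently of $d$, and $f^*T_{\p^4}$ is a quotient of $\OO(d)^5$. So $N_C$ is ample for $d\gg1$. Blow up a point of $C\setminus o$. Now $N_C=\bigoplus\OO(a_i)$ with $a_i\geq0$, and $C$ crosses a smooth, projective, imaginary divisor at one point. If $a_1>0$, blow up a smooth surface in this divisor through that point, tangent to the sum of the other two summands. This lowers $a_1$ by one and keeps $a_2,a_3$. Repeat, using the new divisor, until $N_C$ is trivial.
\end{proof}

\begin{lem}\label{gain}
Let $(E',N)$ be attained and let $\Lambda\cong\p^2$ be a divisor in $E'_\C$ that is disjoint from $\bar\Lambda$ and from the $D_j$. Assume that $\Lambda|_\Lambda=\OO(-a)$ and $N|_\Lambda=\OO(1-a)$, where $a\geq2$. Then $\bigl(E',N+J(\Lambda+\bar\Lambda)\bigr)$ is attained for every $J\geq0$, using only centers that are disjoint from the $D_j$.
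\end{lem}

\begin{proof}
We use the following elementary transformation. Let a divisor $G_1$ be a $\p^1$-bundle over $\p^2$ with normal degree $0$ on the fibers, meeting a smooth divisor $G_2$ transversally along a section $\Delta$. There is a section disjoint from $\Delta$, since line bundles on $\p^2$ have no $H^1$. Blow it up and contract $G_1$. The new divisor has all the properties of $G_1$. The divisor $G_2$ is unchanged, but its normal bundle increases by $\Delta$. This can be repeated any number of times.

Now blow up $\Lambda\subset X_\C$. This replaces $N$ by $N-\Lambda$. The new divisor $G=\p\bigl(\OO(-a)\oplus\OO(1-a)\bigr)$ is the blow-up of $\p^3$ at a point $o$, and it meets $E'$ along the plane $\Lambda\not\ni o$. On the exceptional plane $\Lambda_\infty\subset G$ the bundle $\OO(G)$ has degree $1-a$. Twist $G$ by $(a-2)\Lambda_\infty$ and apply (\ref{steps}.3). Then $G=\p^3$, with normal bundle $\OO(-a)$.

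Choose $C$ through $o$ by Lemma \ref{curve} and blow it up. We get $G=B_o\p^3$ back, and it meets $C\times\p^2$ along $\Lambda_\infty$. After $a$ elementary transformations of $C\times\p^2$, the $\p^1$-bundle $G\to\p^2$ has normal degree $0$. Then $J+1$ elementary transformations of $G$ turn $N-\Lambda$ into $N+J\Lambda$.
\end{proof}

\begin{say}[Proof of Theorem \ref{contr}]
Let $\Delta\subset P$ be the closure of the union of the sections in (\ref{contr}.2), and set $D=\sum D_j$.

\medskip
{\it Step 1: three multisections.} Choose non-real numbers $t_1,t_2,t_3$ such that the $t_i,\bar t_i$ are all distinct. In the two cases set
$$
\Lambda_i=Z\times\{t_i\}\qquad\mbox{or}\qquad
\Lambda_i=\p^1\times(x_1^2+x_2^2=t_ix_0^2),
$$
where $\F_1$ is the blow-up of $(1{:}0{:}0)$. The $\Lambda_i,\bar\Lambda_i$ are rational surfaces without real points, finite over $Z$, and they belong to one linear system $|L|$. There is an open subset $Z^\circ\subset Z$ with imaginary complement over which they and the components of $\Delta$ are smooth and pairwise disjoint, the latter being sections. By blow-ups $P_0\to P$ over $Z\setminus Z^\circ$, make the $\Lambda_i,\bar\Lambda_i$ smooth, disjoint from each other and from $\Delta$.

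By Lemma \ref{conv}, applied to a common resolution, some $(P_0,N)$ is attained. The divisor $D|_{P_0}-\Delta$ is effective and imaginary. After twisting by it,
$$
D|_{E}=\Delta.\eqno{(*)}
$$
From now on all centers, except those of twists, are disjoint from $D$. Thus $(*)$ is preserved.

\medskip
{\it Step 2: turning the $\Lambda_i$ into planes.} We apply (\ref{steps}) to the divisor $\Lambda_i$ in the threefold $P_0$. Factor a birational map $\Lambda_i\dashrightarrow\p^2$ into blow-ups and blow-downs of points. Before contracting a $(-1)$-curve, twist by a general very ample curve and by a multiple of the $(-1)$-curve itself, so that (\ref{steps}.3) applies. At the end, twist until the normal bundle is negative and then blow up a general line. We get a threefold $P^\flat\approx P$ with disjoint planes $\Lambda^\flat_i,\bar\Lambda^\flat_i$ whose normal bundles are $\OO(-a_i)$, $a_i\geq2$, and with imaginary divisors $F_i$ that cut out lines on them.

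The map $P_0\dashrightarrow P^\flat$ is an isomorphism outside some curves $\Gamma_i\subset\Lambda_i$ and their conjugates. A smooth rational surface has a birational map to $\p^2$ that is an isomorphism near any given finite set, so $\Gamma_i$ can be made to avoid any finite set. Choosing the $\Gamma_i$ one after the other, we arrange that $Z^\circ\cap\rho(\Gamma_1)\cap\rho(\Gamma_2)$ is finite and disjoint from $\rho(\Gamma_3)$. Thus the three sets
$$
R_i:=\rho(\Gamma_i\cup\bar\Gamma_i)\cup(Z\setminus Z^\circ)
$$
have no real point in common.

\medskip
{\it Step 3: raising the normal bundle.} Let $Q\to P_0$ be a sequence of smooth blow-ups over the $\Gamma_i,\bar\Gamma_i$ that resolves the map to $P^\flat$. By Lemma \ref{conv}, some $(P^\flat,N)$ is attained. Twisting by $\Lambda_i^\flat$ raises the degree of $N$ on $\Lambda_i^\flat$ by $a_i$, and twisting by $F_i$ lowers it by $1$. So we may assume that this degree is $1-a_i$.

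Let $\Theta$ be the pull-back of $\sum(\Lambda_i^\flat+\bar\Lambda_i^\flat)$ to $Q$. By Lemmas \ref{gain} and \ref{conv}.2, there is a line bundle $N_1$ such that $(Q,N_1+J\Theta)$ is attained for every $J\geq0$.

\medskip
{\it Step 4: returning to $P_0$.} Let $H$ be very ample on $Z$. Given $z\in Z(\R)$, choose $i$ with $z\notin R_i$. Over $Z\setminus R_i$, the pull-backs to $Q$ of $\Lambda^\flat_i+\bar\Lambda^\flat_i$ and of $\Lambda_i+\bar\Lambda_i\subset P$ agree. Let $\sigma$ be a real section of $mH$ that vanishes to high order on $R_i$, but not at $z$. Then the divisor
$$
\Theta+\dv\sigma-(\Lambda_i+\bar\Lambda_i)\in|\Theta+mH-2L|
$$
on $Q$ is effective and has no real points over $z$. One value of $m$ works for every $z$, so this linear system has no real base points. Taking a sum of squares, we conclude that
$$
2\Theta\sim 4L-2mH+(\mbox{effective, imaginary}).
$$
Let $F$ be the sum of the total transforms of the exceptional divisors of the successive blow-ups in $Q\to P_0$. All centers lie over the imaginary divisor $\sum(\Lambda_i+\bar\Lambda_i)$, hence $N_1\sim N_2+F+(\mbox{effective, imaginary})$ for some line bundle $N_2$ on $P_0$. Take $J=2j$, twist away the imaginary divisors and apply (\ref{steps}.3) repeatedly. We find that $\bigl(P_0,N_2+j(4L-2mH)\bigr)$ is attained.

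\medskip
{\it Step 5: contraction.} For $j\gg1$ the degree of this bundle on the fibers of $\rho$ is positive, and it is odd by (\ref{contr}.1). The imaginary divisor $Z\times\{\pm\sqrt{-1}\}$, resp.\ $\p^1\times(x_0^2+x_1^2+x_2^2=0)$, has degree $2$ on the fibers. Twisting by a multiple of it, we reach degree $-1$. Remove the part of $E$ that lies over $Z\setminus Z^\circ$, contract the rest to $Z^\circ$ and compactify. By $(*)$, each $D_j$ cuts out a section or nothing on the contracted divisor, so it maps isomorphically onto its image. \qed
\end{say}

\section{Topology of non-orientable 4-manifolds}\label{sec.top}

In this section manifolds, blow-ups and contractions are differentiable. Let $M$ be a closed, connected, non-orientable 4-manifold with orientation character $w$. A loop is {\it odd} if it reverses the orientation and {\it even} otherwise.

\begin{say}[Flips]\label{flip}
Let $\R^*$ act on $\R^2_x\times\R^3_y$ with weights $1$ on $x$ and $-1$ on $y$. The manifolds
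$$
\Omega_-=\bigl((\R^2\setminus0)\times\R^3\bigr)/\R^*\qquad\mbox{and}\qquad
\Omega_+=\bigl(\R^2\times(\R^3\setminus0)\bigr)/\R^*
$$
agree outside the circle $\kappa=(y=0)$ and the surface $Y=(x=0)\cong\rp^2$. Every simple odd loop in $M$ has a neighborhood $\Omega_-$, and the {\it flip} replaces it by $\Omega_+$. This is the circle sum with $\rp^4$ used in \cite{hkt}. It divides $\pi_1(M)$ by the relation $\kappa^2=1$.

Let $Z\subset M$ be a closed surface that meets $\Omega_-$ in the M\"obius band $(y_2=y_3=0)$. After the flip it becomes a surface $Z'$ that crosses $Y$ at one point, and $Z$ is the blow-up of $Z'$ at this point. Let $K\cong\F_1(\R)$ be the blow-up of $Y$ at the same point.

Starting with $M$, blow up $Z$ to get a hypersurface $E_Z$, and then blow up the torus $E_Z|_\kappa$. Starting with the flip of $M$, blow up $Z'$ and then $Y$. The two results agree: over $\Omega_\pm$, both are the total space of $\OO(-1,-1)$ on
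$$
E_Y=\rp^1\times K.
$$
The contraction $E_Y\to E_Z|_\kappa$ is induced by the ruling $K\to\rp^1$, and $E_Y\cap E_Z$ is a section of it.
\end{say}

\begin{say}[Inserting a sphere]\label{sphere}
Near the crossing point, choose coordinates $(z_1,z_2)\in\C^2$ in which $Z'$ and $Y$ are the axes. The complex blow-up of the origin adds a summand $\cp^2$ and produces a chain of surfaces $Z',\Sigma,Y$, where $\Sigma$ is the exceptional sphere.

Blowing up these three surfaces is the same as blowing up the origin of $\R^4$ and then the two axes. This in turn is the same as blowing up the torus $E_Z\cap E_Y$ in (\ref{flip}). The new hypersurface $E_\Sigma$ is $\rp^3$ blown up along two skew lines, and its contraction to $E_Z\cap E_Y$ collapses the lines that meet both. These lines map onto the circles of $\Sigma$ through the two crossing points.

Let $K'\cong\F_1(\R)$ be the blow-up of $\Sigma$ at those points, ruled by these circles. The real direction of $z_1$ trivializes the $\rp^1$-bundle $E_\Sigma\to K'$. So again $E_\Sigma=\rp^1\times K'$, the contraction is induced by the ruling of $K'$, and $E_Z$, $E_Y$ meet $E_\Sigma$ in disjoint sections.
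\end{say}

\begin{say}[The two moves]\label{moves}{\ }

(\ref{moves}.1) {\it Flip an odd loop $\kappa$, and optionally insert a sphere.} For $Z$ take the Klein bottle that bounds a thickening of the M\"obius band $(y_2=y_3=0,\ |y_1|\leq1)$ along a nowhere zero normal vector field. Then $Z'\cong\rp^2$ has orientable normal bundle. We call $Z'$ the {\it core} of the move.

\medskip
(\ref{moves}.2) {\it Flop a pair of loops.} Let $c,d\in\pi_1(M)$ with $c$ even and $d$ odd. Let $F$ be $\F_1(\R)$ with an open disc removed. Embed $F\times[0,1]$ into $M$ so that a fiber represents $c$ and a section represents $d$. This is possible with trivial normal bundle, since $F$ retracts to a graph and $w_1(F)=w|_F$. Let $Z$ be the boundary of $F\times[0,1]$.

Choose two disjoint one-sided curves $\kappa_1,\kappa_2\subset F\times\{1\}$ with planar complement. They are odd, and $N_Z|_{\kappa_i}$ is trivial, hence isomorphic to $\OO(-1)^2$. So we can flip both as in (\ref{flip}). Then $Z'=F\cup(\mbox{disc})$ is a Klein bottle, crossed by $Y_1$ and $Y_2$. From $N_Z=N_{Z'}\otimes\OO(\kappa_1+\kappa_2)$ we get $w_1(N_{Z'})=w_2(N_{Z'})=0$. Insert a sphere $\Sigma$ between $Z'$ and $Y_1$. Now $w_2(N_{Z'})\neq0$. Orientable plane bundles on the Klein bottle are classified by $w_2$, hence
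$$
N_{Z'}\cong\OO(-1)^2,
$$
where $\OO(-1)$ is the tautological bundle of $Z'\to\rp^1$.

Blow up $Z'$, and contract the hypersurface $Z'\times\rp^1$ along the fibers of $Z'\to\rp^1$. It is mapped to a torus $T=\rp^1\times\rp^1$, the {\it core} of the move. The surfaces $Y_2$ and $\Sigma$ are replaced by their blow-ups at one point. Each of these meets $T$ cleanly along its exceptional curve, which is identified projectively with a fiber of $T\to\rp^1$. We arrange that the two fibers are different.
\end{say}

\begin{say}[Undoing the moves]\label{undo}
A move takes place near a graph, and a graph can be pushed off finitely many surfaces. So in a sequence of moves leading from $M$ to $M'$, we may assume that the surfaces $Z$ of different moves are disjoint in $M$, and that the surfaces created by different moves are disjoint in $M'$.

Starting with $M'$, blow up the cores, then the surfaces $\Sigma$ and then the surfaces $Y$. By (\ref{flip}--\ref{moves}), we recover $M$ by contracting first the $E_\Sigma$, then the $E_Y$ and finally the hypersurfaces $E_Z$ lying over the cores. The rulings of $E_\Sigma$ and $E_Y$ were described above.

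In (\ref{moves}.1), $E_Z\to Z$ is the pull-back of the trivial bundle $\p(N_{Z'})\to Z'$. In (\ref{moves}.2), there is an isomorphism of $\rp^1$-bundles over $T$
$$
\p(N_T)\cong T\times_{\rp^1}Z'=Z'\times\rp^1\eqno{(\ref{undo}.1)}
$$
under which $Y_2$ and $\Sigma$ meet $\p(N_T)$ along two fibers of the projection to $Z'$. Blowing up these fibers gives $E_Z=Z\times\rp^1\to Z$.
\end{say}

\begin{say}[Effect on $\pi_1$]\label{pi1}
Let $G(M)$ be the quotient of $\pi_1(M)$ by the squares of all odd elements. In $G(M)$, conjugation by an odd element inverts every even element, so the even elements form a finitely generated abelian group. Flips and complex blow-ups do not change $G(M)$.

Consider the last step of (\ref{moves}.2), and let $\mu$ be the meridian of $Z'$. It bounds the M\"obius band $Y_2\setminus Z'$, so it is the square of an odd loop in the complement of $Z'$. The meridian of $T$ is $c^2\mu^{s}$ for some $s$. Hence (\ref{moves}.2) divides $G(M)$ by the relation $c^2=1$. In particular, both moves preserve $V:=H_1(M,\z/2)$ and $w\in V^*$.
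\end{say}

\begin{say}[Effect on cup products]\label{cup}
Cup product defines a linear function $[M]$ on the space $\Sym^4V^*$ of quartic forms $q$ on $V$. Complex blow-ups do not change it.

A flip, and the last step of (\ref{moves}.2), consist of one blow-up followed by one contraction. Let $E$ be the exceptional hypersurface, $e$ its dual class, and $c\in V$ the class of the contracted fibers. On the blow-up, $x\in V^*$ is replaced by the class $x+x(c)e$, which vanishes on these fibers. So $[M](q)$ changes by the value of
$$
\bigl(q(x+x(c)e)-q(x)\bigr)/e
$$
on the fundamental class of $E$.

For a flip, $E=\rp^1\times\rp^2$ with generators $a,b$, and $e|_E=a+b$, $x|_E=x(\kappa)a$. The change is $q(\kappa)(b^4-a^4)/(b-a)$, that is,
$$
q(\kappa).\eqno{(\ref{cup}.1)}
$$
In (\ref{moves}.2), $E=Z'\times\rp^1$. Let $h$ be the tautological class of $Z'$, $t$ the class of a fiber and $b$ the generator on $\rp^1$. Then $t^2=b^2=0$, $h^2=ht$ and $e|_E=h+b$. Also $x|_E=x(c)h+x(d)t$, possibly after replacing $d$ by $d+c$. Expanding $q(bc+td)-q(hc+td)$ and dividing by $b-h$, we find that the change is
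$$
q(c)+\partial_dq(c).\eqno{(\ref{cup}.2)}
$$
Here $\partial_d$ is the formal derivative in the direction $d$. Note that $\partial_cq(c)=4q(c)=0$.
\end{say}

\begin{lem}\label{span}
The functions {\rm(\ref{cup}.1--2)}, for $\kappa,d$ odd and $c$ even, span the space of linear functions on $\Sym^4V^*$ that vanish on $(\mathrm{Sq}^1+w)\Sym^3V^*$.
\end{lem}

\begin{proof}
They lie in this space by the Wu formula. Let $q$ be annihilated by all of them; we show that $q\in(\mathrm{Sq}^1+w)\Sym^3V^*$. Write $V=V_0\oplus\z/2$ with $V_0=\ker w$. For a form $p$ on $V_0$ we have $(\mathrm{Sq}^1+w)(w^{2i}p)=w^{2i+1}p+w^{2i}\mathrm{Sq}^1p$. So we may assume that
$$
q=q_4+w^2q_2+w^4q_0,\qquad q_i\in\Sym^iV_0^*.
$$
By (\ref{cup}.2), $q_4$ and its derivatives vanish at every point of $V_0$. On a line of $\p(V_0)$ defined over $\z/2$, it has three double zeros, so it vanishes identically. A linear subspace of dimension $\geq2$ has at least $7$ hyperplanes, hence $q_4=0$ by induction on the dimension. Now (\ref{cup}.1) says that $q_2+q_0$ vanishes at every point of $V_0$. Thus $q_0=0$ and $q_2=0$.
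\end{proof}

\begin{lem}\label{double}
If $\kappa$ is odd, then two suitable flips along loops in the class of $\kappa$ amount to a surgery along a loop in the class of $\kappa^2$.
\end{lem}

\begin{proof}
The disc bundles of $\Omega_-$ and $\Omega_+$ glue together to $\rp^4$. Let $W$ be the complement in $\rp^4$ of tubular neighborhoods of two disjoint lines. A flip inserts $W$ between a tubular neighborhood $H$ of $\kappa$ and $M\setminus H$. A neighborhood of $\rp^2$ is obtained from a neighborhood of a line by attaching a 2-handle along twice the line. So $W$ is a collar with one such 2-handle. An isometry of $\rp^4$ exchanges the two lines, so this holds at either end. Flipping the center of $H$ once more, with the mirror identification, inserts the double of $W$. This is the stated surgery.
\end{proof}

\begin{prop}\label{top}
Let $M^*$ be a closed, connected, non-orientable 4-manifold with $\pi_1(M^*)\cong H_1(M,\z/2)$. For all $k\gg1$, the manifold $M^*\#k\cp^2$ is obtained from $M$ by the moves {\rm(\ref{moves})}.
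\end{prop}

\begin{proof}
Identify $\pi_1(M^*)$ with $V$ so that the orientation characters agree. Apply (\ref{moves}.2) to generators $c$ of the even part of $G(M)$. By (\ref{pi1}) we get $G(M)=V$, and further moves preserve this. By the Wu formula and Lemma \ref{span}, more moves achieve $[M]=[M^*]$. The kernel of $\pi_1(M)\to V$ is normally generated by finitely many squares of odd elements. Flip each of these elements twice. This keeps $[M]$ and gives $\pi_1(M)=V$.

An odd central element acts on $H_4(V,\z^w)$ both trivially and by $-1$. So this group is killed by 2 and injects into $H_4(V,\z/2)$, the dual of $\Sym^4V^*$. By Theorem \ref{kreck}, $M\#a\cp^2$ is diffeomorphic to $M^*\#b\cp^2$ for some $a,b$.

Now $\kappa^2=1$ for every odd $\kappa$, so two flips as in Lemma \ref{double} add an $S^2$-bundle over $S^2$ as a summand. Inserting one or two spheres, we add $3\cp^2$ or $4\cp^2$ instead; orientations of the summands do not matter, since $M$ is non-orientable. Thus we can add any number $\geq6$ of copies of $\cp^2$.
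\end{proof}

\section{Approximation by rational surfaces}\label{sec.approx}

A {\it solitary node} of a surface in a fourfold is a real point where the surface has two smooth, conjugate branches that meet transversally. In suitable local coordinates the branches are $(z_1=z_2=0)$ and $(\bar z_1=\bar z_2=0)$. On real points, blowing up the surface is the complex blow-up of $0\in\C^2$.

We use the Weierstrass theorem in the following form; cf.\ \cite[Chap.~12]{bcr}. Let ${\mathcal V}$ be a vector bundle on a smooth, projective real variety, $A$ a very ample line bundle and $\sigma$ a section of $A^2$ without real zeros. Every smooth section of ${\mathcal V}$ over the real part is a $C^\infty$-limit of sections $F_m/\sigma^m$ with $F_m\in H^0({\mathcal V}\otimes A^{2m})$, and finitely many jets can be interpolated. On a smooth real curve or rational surface, every line bundle on the real part is algebraic.

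\begin{say}[The starting variety]\label{start}
Fix $r\geq1$, general real planes $L_1,\dots,L_{r-1}\subset\p^4$ and general real points $q_j\in L_j$. Let $C_0$ be the conic without real points. Consider real maps $\nu\colon C_0\times\p^1\dashrightarrow\p^4$ of bidegree $(2m,1)$ satisfying two conditions. For each $j$, some fiber maps onto a non-real line in $L_j$ through $q_j$, with a fixed 1-jet that makes $q_j$ a solitary node. There are also $k_0$ further solitary nodes, given by fixed 1-jets.

These are interpolation conditions on finitely many fibers, and conjugate points lie on different fibers. So for $m\gg1$, transversality shows that a general such $\nu$ is a morphism, and that the real points of its image $S_0$ are finitely many solitary nodes, of which only the $q_j$ lie on the planes.

Let $\pi\colon X_0\to\p^4$ be obtained by blowing up $S_0$ and then the $L_j$. Near $q_j$ we can take $L_j=(z_2=\bar z_2=0)$, so the strict transform of $L_j(\R)$ crosses the sphere over $q_j$ once. Let $H_j\subset X_0(\R)$ be the hypersurface over $L_j$. We have
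$$
X_0(\R)\cong M_r\#k\cp^2,
$$
where $k\geq k_0$ and the non-orientable manifold $M_r$ does not depend on $k_0$.

We claim that $\pi_1(M_r)=(\z/2)^r$. Assume that the fundamental group is $V=(\z/2)^j$ just before $L_j$ is blown up. The strict transform of $L_j(\R)$ contains a line and a fiber of each earlier $H_i$, so its fundamental group maps onto $V$. Its meridian is killed by the sphere over $q_j$, so the complement has group $V$ too. By van Kampen's theorem, the group of the blow-up has order $\leq2|V|$. Its first homology modulo 2 has dimension $j+1$, which proves the claim.
\end{say}

By a {\it configuration} we mean a sequence of smooth embeddings $f_i\colon Y_i(\R)\to X_0(\R)$, where the $Y_i$ are smooth, projective, rational surfaces. We require that no three images meet, and that each one meets the union of the earlier ones either not at all, or transversally in one point, or cleanly along one circle. In the last case the circle is the real part of a curve $\ell\cong\p^1$ in both surfaces, and the two copies are identified algebraically.

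\begin{prop}\label{approx}
After composing with a diffeomorphism of $X_0(\R)$, every configuration consists of rational maps that are regular at the real points and have the following property. The Zariski closure of each image is smooth along $f_i(Y_i(\R))$, and its other real points are solitary nodes. These nodes are distinct, and they lie outside the configuration and outside the exceptional locus of $\pi$.
\end{prop}

\begin{proof}
An isotopy of configurations extends to $X_0(\R)$, so we may deform the $f_i$. First put them, and their intersections, in general position with respect to the $H_j$, the exceptional spheres and the intersections of these. Then we treat the surfaces one by one, adjusting the later ones each time.

Let $f\colon Y(\R)\to X_0(\R)$ be the next surface and set $g=\pi\circ f$. If it meets an earlier surface at a point or along $\ell$, then $f$ is prescribed and regular there. In the latter case we also know, by the last paragraph of the proof, that $g|_\ell$ sends non-real points to non-real points.

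\medskip
{\it Step 1: the preimages of the $H_j$.} Approximate an equation of the curve $f^{-1}(H_j)$, keeping its zeros on $\ell$. After a small reparametrization fixing the prescribed locus, $f^{-1}(H_j)=B_j(\R)$ for a smooth projective curve $B_j\subset Y$. Approximate $g|_{B_j(\R)}$ by a general morphism $\phi\colon B_j\to L_j$ of high degree that agrees with $g$ at the real points where $B_j$ meets $\ell$ or another $B_i$. Only finitely many non-real points of $B_j$ have a real image, and these images avoid $q_j$ and the other planes.

After a small deformation, $g=\phi$ on the $B_j(\R)$. Indeed, any map close to $g$ that sends $B_j(\R)$ into $L_j$ lifts near $B_j(\R)$ to a map close to $f$: divide the two equations of $L_j$ by a local equation of $B_j$.

\medskip
{\it Step 2: the preimages of the spheres.} These are finitely many points $y$. Near each of them $(z_1,z_2)\circ g=\zeta\cdot(a_1,a_2)$, where $\zeta$ is a smooth complex coordinate on $Y(\R)$ and $(a_1,a_2)\neq0$. Choose a curve $B_0\subset Y$ whose only real points are the points $y$, each an ordinary node with tangent cone $\zeta\bar\zeta=0$.

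The normalization $B_0^\nu$ has no real points. By Witt's theorem \cite{witt}, $C_0\times\p^1$ is rational over its function field, so weak approximation holds. Hence there is a real morphism $B_0^\nu\to C_0\times\p^1$ whose composite $\phi$ with $\nu$ has the same 1-jet as $g$ on each branch at each $y$. The first coordinate of this morphism is finite. Choosing the second one suitably, we ensure that no other point of $B^\nu_0$ maps to one of the finitely many real points of $S_0$.

Extend $\phi$ to a real analytic germ $g_1$ at $y\in Y$. The functions $z_i\circ g_1$ vanish on one branch of $B_0$, so they are divisible by its equation. Thus $g_1$ lifts to a germ that crosses the sphere at $f(y)$, with the same normal derivative as $f$. After an isotopy supported near $y$, we have $g=g_1$ near $y$.

\medskip
{\it Step 3: approximation.} Let $B$ be the union of $B_0$, the $B_j$ and the prescribed curve $\ell$, if there is one. Blow up non-real points of $Y$ until the only singularities of $B$ are real nodes, and until $B$ meets the curves $\ell'$ along which later surfaces are attached only at real points. We have a morphism $\phi\colon B\to\p^4$, where $\phi|_\ell=g|_\ell$.

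Let ${\mathcal V}\subset\OO_Y^5$ be the sheaf of vectors whose restriction to $B$ lies in $\phi^*\OO(-1)$. It is locally free of rank 5. Near $B=(t=0)$, its sections are
$$
F=s\,\tilde\phi+t\,G,\eqno{(\ref{approx}.1)}
$$
where $\tilde\phi$ is a fixed local extension of a vector representing $\phi$, and $s,G$ are arbitrary.

By Steps 1 and 2, $g$ is given by a smooth section of ${\mathcal V}\otimes{\mathcal L}$ for some line bundle ${\mathcal L}$. Approximate it by $F\in H^0({\mathcal V}\otimes{\mathcal L}\otimes A^{2m})$, interpolating at the prescribed point if there is one. The divisions in Steps 1 and 2 depend continuously on $(s,G)$. So $F$ lifts to a rational map $Y\dashrightarrow X_0$ that is regular along $Y(\R)$ and close to $f$ there.

\medskip
{\it Step 4: general position.} For $m\gg1$, real sections have independent, arbitrary 1-jets at any two points that are neither equal nor conjugate; these jets are complex at non-real points. We take $F$ general and count real dimensions. Real points of $X_0$ lie over $\rp^4$, so we need to find the non-real points $y\in Y(\C)$ that contribute a point of $\rp^4$.

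If $y\notin B$, then $F(y)$ is an arbitrary vector. So $F$ does not vanish there, and it is transversal to $\rp^4$, which has codimension 4. We get a discrete semialgebraic set, hence finitely many conjugate pairs, and each pair gives a solitary node. These nodes are distinct. They avoid $F(Y(\R))$ and any given subset of $\rp^4$ of dimension $\leq2$, such as the real points of the centers and of the other surfaces. Likewise $F(Y(\R))$ avoids the solitary nodes of the earlier surfaces.

On $B$, the coefficient $s$ in (\ref{approx}.1) has simple zeros, at points $y$ where $\phi(y)$ is not real. One blow-up resolves $F$ at such a point, and the exceptional curve maps to a general line through $\phi(y)$. This line misses $\rp^4$, because the lines through $\phi(y)$ depend on 6 real parameters.

At the other non-real points of $B$ we have $F(y)=\phi(y)$. This is real only for the finitely many points of the $B_j$ found in Step 1. There the derivative of $F$ normal to $L_j$ is a general complex vector, so the lift to $X_0$ is regular and not real.

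This determines the real points of the Zariski closure, and shows that it is smooth along the image of $Y(\R)$. Finally, the non-real points of a curve $\ell'$ lie outside $B$ and form a set of dimension 2, so none of them maps to $\rp^4$.
\end{proof}

The solitary nodes are removed by blow-ups that Theorem \ref{contr} can undo.

\begin{say}[Removing a solitary node]\label{node}
Let $p$ be a solitary node of a surface $Y\subset X_0$, outside the exceptional locus of $\pi$, and let $\Pi$ be the tangent plane of one branch. It contains no nonzero real vector. Choose a small round circle $C$ through $p$ and blow it up. Since $N_C$ is trivial near the real points, the exceptional divisor is $E_C\approx\p^1_\tau\times\p^2$, where $\tau(p)=0$.

The two branches meet $E_C$ transversally along conjugate lines in the fiber $\tau=0$. These lines cross at their only real point $y$. Choose a small round 2-sphere $S\supset C$ such that $T_pS/T_pC\neq y$. In suitable coordinates $S$ meets $E_C$ along $\p^1\times(0{:}0{:}1)$, and the two lines are $(\tau=x_1^2+x_2^2=0)$. Consider the surface
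$$
S'=\bigl(\tau(\tau-1)x_0^2+(1+\tau^2)(x_1^2+x_2^2)=0\bigr)\subset E_C.
$$
Multiplying $x_1+\sqrt{-1}x_2$ by $1+\sqrt{-1}\tau$ shows that $S'$ is $\approx$ to a quadric whose real part is a sphere. Its real part misses that of $S$. Blow up $S'$ and $S$.

The surface $S'$ contains both lines and is tangent to the fiber $\tau=0$ at $y$. So its normal space at $y$ is identified with the real 2-plane in $T_pX_0$ spanned by $T_pC$ and the direction $y$. Near $y$, the branch of $Y$ meets $S'$ in a Cartier divisor. Its strict transform therefore has a single point over $y$, namely the intersection of $\Pi$ with the complexification of this 2-plane. This point is not real. Thus $Y$ no longer has real points over $p$.

The three new divisors are
$$
E_{S'}\approx S'\times\p^1,\qquad E_C\approx\p^1\times\F_1,\qquad E_S\approx S\times\p^1.
$$
On real points they can be contracted in this order, giving back $X_0(\R)$. Indeed, blowing up $C$ and then $S$ is the same as blowing up $S$ and then $E_S|_C$. The divisor $E_C$ meets $E_{S'}$ in a section, and $E_S$ meets $E_C$ in a section.
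\end{say}

\section{Proof of the main theorem}

\begin{say}[Proof of Theorem \ref{main}]
Let $M$ be closed, connected and non-orientable, and set $r=\dim H_1(M,\z/2)$. Take $X_0$ as in (\ref{start}) with $k_0\gg1$. By Proposition \ref{top}, $X_0(\R)$ is obtained from $M$ by the moves (\ref{moves}).

The cores and the surfaces $\Sigma$ and $Y$ of these moves, in this order, form a configuration. Its members are parametrized by $\p^2$, $\F_1$, $\p^1\times\p^1$ and the quadric sphere, in such a way that the rulings of $K$, $K'$ and $T$ in Section \ref{sec.top} are the standard algebraic ones. Make the configuration algebraic by Proposition \ref{approx}. Remove the solitary nodes by (\ref{node}), working in disjoint small balls. All surfaces are now smooth at their real points, and we blow them up in the order given in (\ref{undo}).

We get a smooth, projective variety $\tilde X$ with a birational morphism to $\p^4$. Let $D\subset\tilde X$ be the sum of the divisors
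$$
E_{S'},\ E_C,\ E_S,\ E_\Sigma,\ E_Y,\ E_Z.
$$
Then $D$ is exceptional, and contracting the real parts of its components in this order turns $\tilde X(\R)$ into $M$. It remains to check that their rulings can be taken as in Theorem \ref{contr}. For the first three kinds this was done in (\ref{node}).

Each $E_\Sigma$ and $E_Y$ is $\approx$ to $\p(N)$ for an algebraic bundle $N$ of rank 2 on $\F_1$. Its ruling is given by a smooth trivialization of the $\rp^1$-bundle $\p(N)$, that is, by a smooth isomorphism $N\cong{\mathcal L}^2$ with the sum of two copies of a line bundle. Approximating this by a regular isomorphism identifies the divisor with $\p^1\times\F_1$. The neighboring components meet it along preimages of sections of $\F_1\to\p^1$, hence along sections of the ruling.

For $E_Z$ in (\ref{moves}.1), a regular trivialization gives $E_Z\approx\F_1\times\p^1$, ruled over $\F_1$. For $E_Z$ in (\ref{moves}.2), approximate the bundle isomorphism underlying (\ref{undo}.1) by a regular one that still sends the normal directions of $Y_2$ and $\Sigma$ to the same constant lines. This is a linear condition along two fibers of $T$, which defines a locally free subsheaf, so the Weierstrass theorem applies. We get $E_Z\approx Z\times\p^1$, where $Z$ is the blow-up of $\F_1$ at two real points.

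Nearby bundle isomorphisms are joined by a segment of isomorphisms. So each algebraic ruling is isotopic to the differentiable one, through rulings for which the neighboring components remain sections. Such an isotopy extends to the ambient manifold, preserving these components. Therefore the successive contractions along the algebraic rulings also produce $M$.

Now apply Theorem \ref{contr} to the components of $D$ in the above order. At each step the remaining components are unchanged up to $\approx$, their sum stays exceptional, and near real points they meet the next divisor to be contracted only in disjoint sections. At the end we get a rational, real Moishezon fourfold whose real part is diffeomorphic to $M$. \qed
\end{say}

\section{Related problems}

\begin{say}[Orientable 4-manifolds]\label{orient}
Both moves in (\ref{moves}) need odd loops. For orientable $M$, Corollary \ref{cor} gives a model of $M\#\rp^4$, but our construction does not make the hypersurface $\rp^3$ algebraic, so it does not give a model of $M$. One could try to use flops along tori instead. This leads to contractions in which another divisor contains whole fibers. Theorem \ref{contr} does not cover that situation, because the multisections $\Lambda_i$ can then no longer be separated from the other divisors over a neighborhood of $Z(\R)$.
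\end{say}

\begin{say}[Higher dimensions]
In an $n$-fold, the extra real points of a general subvariety of codimension 2 are expected to form a set of dimension $n-4$. For $n\geq5$ its Zariski closure need not be rational, whereas Step 2 of the proof of Theorem \ref{contr} uses the rationality of the base. A contraction theorem for divisors that are ruled over more general bases would be a natural first step toward the nonprojective Nash conjecture in all dimensions.
\end{say}

\end{document}
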